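\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\db}{\bar\partial}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Hot spots on simply connected surfaces]{A sharp curvature condition for the hot spots property\\ on simply connected surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a simply connected Riemannian surface of finite area, with Gauss curvature $K$ and second Neumann eigenvalue $\mu$. We prove that if $K\le\mu/2$, then no second Neumann eigenfunction has an interior critical point, unless $S$ is a round sphere or a once-punctured round sphere. The constant $1/2$ is best possible. Nothing is assumed about the boundary or about the multiplicity of $\mu$. In particular, the strict hot spots property holds on every simply connected planar domain of finite area, and on every simply connected surface of finite area and variable nonpositive curvature. We also prove a version for mixed boundary conditions.
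\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a smooth connected Riemannian surface of finite area $|S|$. We regard $S$ as a manifold without boundary, not necessarily complete. For example, $S$ may be an open triangle, or any other planar domain of finite area. Put $H^1(S)=\{w\in L^2(S):\nabla w\in L^2\}$ and
\[
\mu=\mu(S)=\inf\Big\{\frac{\int_S|\nabla w|^2\,dA}{\int_S w^2\,dA}\;:\;0\neq w\in H^1(S),\ \int_S w\,dA=0\Big\}.
\]
A \emph{second Neumann eigenfunction} is a real function $u$ attaining this infimum. One exists whenever $H^1(S)$ embeds compactly in $L^2(S)$, but we do not assume compactness. If $u$ exists, then $\mu>0$, $u$ is smooth, and $-\Delta u=\mu u$. Rauch's hot spots conjecture, in its strict form, says that $u$ attains neither its supremum nor its infimum in $S$. The absence of critical points in $S$ is a stronger property.

\subsection*{Previous results}
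Judge and Mondal \cite{JM} proved that $u$ has no interior critical point when $S$ is a Euclidean triangle. Chen, Gui and Yao \cite{CGY} then settled the question of critical points on the sides. The conjecture fails for some planar domains with holes \cite{BW} and for some metrics on the disc \cite{Fr}. In September 2026, OpenAI \cite{OAI} proved the absence of interior critical points on all smooth bounded simply connected planar domains. The strongest later results that we know of are the following.
\begin{itemize}
\item Li \cite{Li} excludes interior critical points on bounded simply connected planar \emph{H\"older} domains. These are the domains whose Riemann map has derivative in $L^p$ for some $p>2$. See also \cite{Pin} for convex corners, and \cite{Ban2} for strict hot spots on Lipschitz domains.
\item Deng, Jiang, Yang and Zou \cite{DJYZ} exclude them on bounded simply connected \emph{Lipschitz} domains in surfaces of \emph{constant} curvature: in $\R^2$, in $\mathbb H^2$, and in $\mathbb S^2$ provided the closure lies in an open hemisphere and $\mu>2$.
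\item For rougher simply connected planar domains, Burdzy \cite{Bur} and Ba\~nuelos \cite{Ban1} obtain the \emph{non-strict} hot spots property, assuming that $\mu$ is simple and that the embedding is compact.
\end{itemize}
As Li points out, his theorem does not reach all bounded simply connected domains with compact Neumann resolvent, nor the finite-area class of \cite[\S6, Question 2]{Ban1}. In variable curvature, the positive results we know of concern special geometries, such as thin strips \cite{KT}.

\subsection*{New results}
We remove all boundary regularity, allow variable curvature, and find the optimal curvature bound.

\begin{theorem}\label{main}
Let $S$ be a simply connected Riemannian surface of finite area, and let $u$ be a second Neumann eigenfunction. Suppose that the Gauss curvature satisfies
\[
K\le \tfrac12\,\mu(S)\qquad\text{on }S.
\]
Then $\nabla u$ vanishes nowhere in $S$, unless $S$ is isometric to a round sphere or to a round sphere with one point removed.
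\end{theorem}

\begin{proposition}\label{sharp}
For every $c>1/2$ there is a spherical cap with $K\le c\mu$ on which every second Neumann eigenfunction attains its maximum and minimum only at interior points.
\end{proposition}

The hypothesis of Theorem \ref{main} is automatic when $K\le0$.

\begin{corollary}\label{cor}
Let $S$ be simply connected and of finite area. Suppose that $S$ is
\begin{enumerate}
\item a domain in $\R^2$ or $\mathbb H^2$, bounded or not, with arbitrary boundary; or
\item any surface with $K\le 0$, for instance a geodesic triangle in a Cartan--Hadamard surface or an immersed minimal disc in $\R^n$; or
\item a domain in the unit sphere that omits at least two points and has $\mu\ge2$.
\end{enumerate}
Then every second Neumann eigenfunction $u$ satisfies $\nabla u(x)\neq0$ and $\inf_S u<u(x)<\sup_S u$ for all $x\in S$. The eigenspace of $\mu$ has dimension at most two.
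\end{corollary}

The last assertion holds because $u\mapsto\nabla u(x)$ is injective on the eigenspace. Corollary \ref{cor} contains the theorems on interior critical points in \cite{JM,OAI,Pin,Li,DJYZ}. It also makes the conclusions of \cite{Bur,Ban1} strict and removes their simplicity assumption. Section \ref{sec:mixed} gives a version for mixed boundary conditions.

\subsection*{Method and credits}
We do not use any earlier hot spots theorem, but we do use earlier ideas. Lemma \ref{hodge} is a weak form of Rohleder's variational principle for $\nabla u$ \cite{Roh}. Testing it with boundary multiples of $\nabla u$ is the idea of \cite{OAI}. The choice of just two multipliers, $\cos\theta$ and $\sin\theta$ in a conformal disc, appears in \cite{DJYZ}. Those proofs reduce to kernel inequalities for Schr\"odinger operators by using flatness or constant curvature.

The new step is Section \ref{sec:proof}. There the competitors are built from one holomorphic function, which comes from a weighted orthogonal projection. Their energy is estimated by the Bochner--Kodaira identity, as in H\"ormander's $L^2$ method. This was suggested by the structure of Bergman kernels with logarithmically subharmonic weights \cite{HJS}.

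Besides uniformization, Sobolev space theory and symmetrization, we use two classical facts.
\begin{itemize}
\item \emph{Bol's inequality} \cite{Bol,Bandle}: a smooth compact Riemannian disc with $K\le1$, area $A$ and boundary length $L$ satisfies $L^2\ge A(4\pi-A)$.
\item \emph{Hersch's lemma} \cite{Her}: a finite absolutely continuous measure on $\mathbb S^2$ can be moved by a M\"obius transformation so that its centre of mass is the origin.
\end{itemize}

\section{Reduction to a disc with a Dirichlet gap}\label{sec:gap}

In Sections \ref{sec:gap}--\ref{sec:proof}, $S$ is simply connected and of finite area, and the metric is scaled so that
\[
\mu=2,\qquad K\le1.
\]
By uniformization, $S$ is conformally the unit disc $\D$, the plane, or the sphere.

\begin{proposition}\label{gap}
One of the following holds.
\begin{enumerate}
\item $S$ is the unit sphere, possibly with one point removed.
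\item $S$ is an open unit hemisphere.
\item $S$ is conformally $\D$, $|S|<2\pi$, and there is $\beta\in(0,1)$ such that
\[
2\int_S|w|^2\,dA\le\beta\int_S|\nabla w|^2\,dA\qquad\text{for all }w\in C_c^\infty(S).
\]
\end{enumerate}
\end{proposition}

The area bound is of Szeg\H{o} type; compare \cite{Bandle,PS}, whose method we follow. We give a direct proof because the metric may degenerate at the boundary.

\begin{proof}
Take a conformal coordinate $e^{t+i\theta}$, and let $2\pi n(t)$ be the area of the coordinate disc of radius $e^t$. By Cauchy--Schwarz its boundary length satisfies $L^2\le4\pi^2n'(t)$. Equality holds only if the conformal factor is constant on that circle. Bol's inequality therefore gives
\begin{equation}\label{bol}
n'\ge n(2-n).
\end{equation}

\emph{The plane and the sphere.} By Hersch's lemma we can identify $S$ conformally with $\mathbb S^2$, or with $\mathbb S^2$ minus a point, so that the coordinate functions $x_1,x_2,x_3$ have mean zero on $S$. Their Dirichlet integrals add up to $8\pi$, and $\sum x_j^2=1$. Hence $2|S|\le8\pi$.

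On the other hand, $n$ is positive, increasing and bounded on all of $\R$, so \eqref{bol} forces $n(+\infty)\ge2$. Thus $|S|=4\pi$ and each $x_j$ is a minimizer. So $-\Delta x_j=2x_j$ holds both for the metric of $S$ and for the round metric. The conformal factors therefore agree, and we are in case (1).

\emph{The disc.} Put $M=|S|/2\pi$. For $a\in\D$, use the coordinate $e^{t+i\theta}=(z-a)/(1-\bar az)$, and let $n_a$ be the corresponding function $n$. Define
\[
\gamma_a(t)=\exp\int_0^t(1-n_a(s))\,ds\quad(t\le0),\qquad w_a=\gamma_a(t)e^{i\theta}.
\]
We first find $a$ for which $w_a$ has mean zero. The set $\{t<-T\}$ has Euclidean area at most $\pi e^{-2T}$ in the $z$-disc. By absolute continuity of the area measure, there is $T>0$ with $n_a(-T)\le1$ for every $a$. Then $\gamma_a$ increases on $(-\infty,-T]$. Since also $e^t\le\gamma_a(t)\le e^{-Mt}$, we get $|w_a|\le e^{MT}$ for every $a$.

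For fixed $z$, the value $w_a(z)$ is continuous in $a\ne z$, and it tends to $-a_0$ as $a\to a_0\in\partial\D$. By dominated convergence, $a\mapsto\int_Sw_a\,dA$ extends continuously to $\ol\D$, with boundary values $-|S|a$. By Brouwer's theorem it has a zero $a\in\D$. Fix this $a$ and drop the subscript.

We have $\gamma=O(e^t)$ as $t\to-\infty$, and $(\gamma^2(1-n))'=2\gamma^2(1-n)^2-\gamma^2n'$. Since $\mu=2$,
\begin{align*}
0\le\frac1{2\pi}\int_S\big(|\nabla w|^2-2|w|^2\big)\,dA
&=\int_{-\infty}^0\gamma^2\big((1-n)^2+1-2n'\big)\,dt\\
&=1-M-\int_{-\infty}^0\gamma^2\big(n'-n(2-n)\big)\,dt.
\end{align*}
By \eqref{bol}, $M\le1$. If $M=1$, then equality holds in \eqref{bol} for all $t$. In that case $n=1+\tanh t$ and the conformal factor is radial. The metric is then $\sech^2t\,(dt^2+d\theta^2)$ on $t<0$, which is case (2).

Suppose $M<1$. The function $\sqrt{A(4\pi-A)}$ is increasing and subadditive on $[0,2\pi]$. Filling the holes of each component, we see that $L^2\ge A(4\pi-A)$ holds for every smooth relatively compact open subset of $S$. Faber--Krahn symmetrization (see \cite{Bandle}) then bounds the Rayleigh quotient on $C_c^\infty(S)$ from below by the first Dirichlet eigenvalue of the spherical cap of area $|S|$. This cap is smaller than a hemisphere, so that eigenvalue exceeds $2$. This is case (3).
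\end{proof}

On the hemisphere $\{x_3>0\}$, the second Neumann eigenfunctions are the nonzero combinations of $x_1$ and $x_2$. Their critical points lie on the equator. It remains to prove Theorem \ref{main} in case (3).

\section{The quadratic form}\label{sec:form}

Assume case (3). Fix any point of $S$, and identify $S$ conformally with $\D$ so that this point is $0$. Write the metric as $2V|dz|^2$. The function $V$ is smooth, positive and integrable on $\D$. With $\partial=\partial_z$ and $\db=\partial_{\bar z}$,
\begin{equation}\label{curv}
\partial\db\log V=-KV.
\end{equation}
From now on functions other than $u$ and $V$ may be complex valued, and integrals are over $\D$ with respect to Lebesgue measure. Put
\[
\|F\|^2=\int|F|^2,\qquad\|a\|_V^2=\int V|a|^2,\qquad \cH=H^1(\D)\cap L^2(V).
\]
A function on $\D$ with square integrable gradient lies in $H^1(\D)$, so $\cH=H^1(S)$. This space contains $C^\infty(\ol\D)$ and is stable under multiplication by $C^\infty(\ol\D)$. The definition of $\mu$ gives the first of the following inequalities. Proposition \ref{gap} and Fatou's lemma give the second.
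\begin{align}
4\|w\|_V^2&\le\|\nabla w\|^2&&\text{if }w\in\cH\text{ and }\textstyle\int Vw=0,\label{PN}\\
4\|w\|_V^2&\le\beta\|\nabla w\|^2&&\text{if }w\in H^1_0(\D).\label{PD}
\end{align}
Let $f=\partial u$. Our goal is to prove that $f(0)\ne0$. The weak eigenvalue equation reads
\begin{equation}\label{weak}
\int(f\,\db w+\bar f\,\partial w)=2\int Vuw\qquad(w\in\cH).
\end{equation}

Define
\[
\cD F=-V^{-1}\db F,\qquad Q(F,F')=\int V\,\cD F\,\ol{\cD F'}-\int F\,\ol{F'},\qquad Q(F)=Q(F,F).
\]
Derivatives are taken in the sense of distributions on $\D$. We use $Q(F,F')$ only when both integrals converge absolutely. Note that $\cD(zF)=z\,\cD F$ and $\cD f=u$.

Let $X$ be the space of $\phi\in L^2(\D)$ such that $\cD\phi\in L^2(V)$ and
\begin{equation}\label{X}
\int\phi\,\db w=\int V(\cD\phi)\,w\qquad\text{for all }w\in\cH.
\end{equation}
This is a weak way of saying that $\phi$ vanishes on $\partial\D$. It is a Hilbert space with squared norm $\|\phi\|^2+\|\cD\phi\|_V^2$. It contains all compactly supported $H^1$ functions. By ellipticity of $\db$, it embeds continuously in $H^1_{\rm loc}(\D)$. Taking $w=u$ in \eqref{weak} and \eqref{X} gives
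\begin{equation}\label{null}
Q(f)=0,\qquad Q(\phi,f)=0\quad(\phi\in X).
\end{equation}

Fix $m\in C^\infty(\ol\D)$ with $m=0$ near $0$ and $m=1/z$ near $\partial\D$. Then $\db m$ has compact support. Replacing $w$ by $zw$ and by $mw$ in \eqref{X} shows that $zX\subset X$ and $mX\subset X$.

Call a pair $(F_1,F_2)$ \emph{admissible} if $F_j\in L^2(\D)$, $\cD F_j\in L^2(V)$, and
\begin{equation}\label{adm}
\int(F_1\,\db w+\ol{F_2}\,\partial w)=\int V\big(\cD F_1+\ol{\cD F_2}\big)w\qquad\text{for all }w\in\cH.
\end{equation}
This says weakly that the complex form $F_1\,dz+\ol{F_2}\,d\bar z$ has no normal component on the boundary. Admissible pairs form a real vector space, which contains $X\times X$.

\begin{lemma}\label{hodge}
Put $\kappa=(1-\beta)/2>0$. Every admissible pair satisfies
\[
Q(F_1)+Q(F_2)\ge\kappa\,\big\|\cD F_1-\ol{\cD F_2}\big\|_V^2 .
\]
Consequently $Q$ is an equivalent inner product on $X$, and $\cD X$ is closed in $L^2(V)$.
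\end{lemma}

\begin{proof}
The Helmholtz decomposition of $F_1\,dz+\ol{F_2}\,d\bar z$ on the Euclidean disc gives $p\in H^1(\D)$ and $q\in H^1_0(\D)$ with
\begin{equation}\label{helm}
F_1=\partial(p+q),\qquad\ol{F_2}=\db(p-q),\qquad
\|F_1\|^2+\|F_2\|^2=\tfrac12\|\nabla p\|^2+\tfrac12\|\nabla q\|^2.
\end{equation}
Put $a_\pm=\cD F_1\pm\ol{\cD F_2}$. Then \eqref{adm} says that $\frac12\int\nabla p\cdot\nabla w=\int Va_+w$ for $w\in\cH$. Subtract the mean of $w$ and apply \eqref{PN}. As $\cH$ is dense in $H^1(\D)$, this gives $\|\nabla p\|\le\|a_+\|_V$.

For $w\in C_c^\infty(\D)$, the definition of $\cD$ gives
\begin{equation}\label{adm2}
\int(F_1\,\db w-\ol{F_2}\,\partial w)=\int V\big(\cD F_1-\ol{\cD F_2}\big)w.
\end{equation}
The left side equals $\frac12\int\nabla q\cdot\nabla w$, so \eqref{PD} gives $\|\nabla q\|^2\le\beta\|a_-\|_V^2$. The stated inequality now follows from \eqref{helm} and the identity
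\[
\|\cD F_1\|_V^2+\|\cD F_2\|_V^2=\tfrac12\|a_+\|_V^2+\tfrac12\|a_-\|_V^2.
\]
For $\phi\in X$, the pair $(\phi,0)$ yields $Q(\phi)\ge\kappa\|\cD\phi\|_V^2$. In particular $\|\phi\|\le\|\cD\phi\|_V$. The last two assertions follow.
\end{proof}

\begin{lemma}\label{mult}
The pair $(zf,mf)$ is admissible.
\end{lemma}

\begin{proof}
Both $\cD(zf)=zu$ and $\cD(mf)=mu-V^{-1}f\,\db m$ lie in $L^2(V)$. Condition \eqref{adm} is equivalent to
\begin{equation}\label{toshow}
\int\big(f\,\db(zw)+\bar f\,\partial(\bar mw)\big)=\int Vu\,(z+\bar m)w .
\end{equation}
Since $\bar m=z$ on $\partial\D$, the function $w_0=(\bar m-z)w$ lies in $\cH\cap H_0^1(\D)$. Hence $\int f\,\db w_0=\int\bar f\,\partial w_0$, and \eqref{weak} gives
\begin{equation}\label{w0}
\int\bar f\,\partial w_0=\int Vuw_0.
\end{equation}
Adding \eqref{weak} with test function $zw$ gives \eqref{toshow}.
\end{proof}

The curvature bound enters the rest of the proof only through the next lemma.

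\begin{lemma}\label{bochner}
For $\psi\in C_c^\infty(\D)$,
\[
Q(V\bar\psi)=\|\db\psi\|_V^2-\int(1-K)V^2|\psi|^2\ \le\ \|\db\psi\|_V^2 .
\]
\end{lemma}

\begin{proof}
Let $P\psi=V^{-1}\partial(V\psi)$, so that $\cD(V\bar\psi)=-\ol{P\psi}$. The formal adjoint of $P$ in $L^2(V)$ is $-\db$. By \eqref{curv}, $\db P-P\db=-KV$. Therefore $\|P\psi\|_V^2=\|\db\psi\|_V^2+\int KV^2|\psi|^2$. Now subtract $\|V\bar\psi\|^2$.
\end{proof}

Finally we need a Green function for $Q$ with pole at $0$.

\begin{lemma}\label{green}
There is a function $G=G_0+G_1$ with the following properties. The term $G_1$ lies in $X$. The term $G_0$ is compactly supported, smooth away from $0$, and equal to a nonzero multiple of $\log|z|$ near $0$. Moreover:
\begin{enumerate}
\item[(a)] $Q(\phi,G)=\phi(0)$ for $\phi\in C_c^\infty(\D)$; equivalently, $\partial\cD G=G+\delta_0$;
\item[(b)] $Q(z\chi,G)=0$ for $\chi\in X$;
\item[(c)] $Q(f,G)=0$;
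\item[(d)] $zG\in X$ and $mG\in X$, but $G\notin H^1_{\rm loc}(\D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G_0=-\pi^{-1}V(0)\,\zeta\log|z|^2$, where $\zeta\in C_c^\infty(\D)$ equals $1$ near $0$. Near $0$ we have $\cD G_0=V(0)/(\pi V\bar z)$. Since $\partial(1/\bar z)=\pi\delta_0$, the distribution $r=\partial\cD G_0-G_0-\delta_0$ is a compactly supported function of size $O(1/|z|)$. Thus $r\in L^{3/2}$, and
\begin{equation}\label{param}
Q(\phi,G_0)=\phi(0)+\int\phi\,\bar r\qquad(\phi\in C^\infty(\D)).
\end{equation}
The functional $\phi\mapsto\int\phi\,\bar r$ is bounded on $X$, because $X\subset H^1_{\rm loc}\subset L^3_{\rm loc}$. By Lemma \ref{hodge} and the Riesz theorem, there is $G_1\in X$ with $Q(\phi,G_1)=-\int\phi\,\bar r$ for all $\phi\in X$. This proves (a).

By \eqref{param}, $Q(z\chi,G_0)=\int z\chi\,\bar r$ for smooth $\chi$. Since $|z|\,|\cD G_0|$ is bounded, both sides are continuous in $\chi\in H^1_{\rm loc}$. So the identity holds for $\chi\in X$. As $z\chi\in X$, (b) follows.

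For (c), we have $Q(G_1,f)=0$ by \eqref{null}. Also $Q(G_0,f)=-\int\db(uG_0)=0$, because $uG_0\in W^{1,1}$ has compact support. For (d), note that $zG_0$ and $mG_0$ are compactly supported $H^1$ functions, while $G_0\notin H^1_{\rm loc}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Suppose that $f(0)=0$. We construct an admissible pair of nonpositive energy, and then rule out the case of equality.

\subsection*{Step 1: a holomorphic function}
For $\alpha,c\in\C$, put
\[
g=\alpha f+cG,\qquad v=\cD g.
\]
By Lemma \ref{green}(a),
\begin{equation}\label{dv}
\partial v=g+c\,\delta_0 .
\end{equation}
The function $v$ is the sum of an element of $L^2(V)$ and a compactly supported function of size $O(1/|z|)$. Hence $\bar zv$ and $\cD(mg)$ lie in $L^2(V)$. Project their difference onto the closed subspace $\cD X$:
\begin{equation}\label{proj}
\bar zv-\cD(mg)=\cD\chi+\bar h,\qquad\chi\in X,\quad\bar h\perp\cD X\text{ in }L^2(V).
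\end{equation}
Orthogonality gives $\int h\,\db\phi=0$ for all $\phi\in C_c^\infty(\D)$. So $h$ is holomorphic.

The number $\ol{h(0)}$ depends complex linearly on $(\alpha,c)\in\C^2$. We may therefore fix $(\alpha,c)\neq(0,0)$ such that
\[
h(0)=0\qquad\text{and}\qquad\alpha\in\{0,1\}.
\]
Then $k=h/z$ is holomorphic and lies in $L^2(V)$, and $Vvk$ is integrable. Put
\[
\psi=(1-|z|^2)\,k,\qquad\text{so that}\qquad\db\psi=-h.
\]
The function $(zm-1)g$ is compactly supported and lies in $W^{1,1}$. Since $k$ is holomorphic, $\int k\,\db\big((zm-1)g\big)=0$. In other words, $\int V\,\cD(mg)\,h=\int Vvk$. Multiplying \eqref{proj} by $Vh$ and integrating, we obtain
\begin{equation}\label{key}
\|h\|_V^2=\int Vv\,(|z|^2-1)k=-\int Vv\psi .
\end{equation}

\subsection*{Step 2: the first competitor}
Choose $\xi_j\in C_c^\infty(\D)$ with $0\le\xi_j\le1$, with $\xi_j=1$ on $\{|z|\le1-1/j\}$, and with $|\nabla\xi_j|\le Cj$. Put $\psi_j=\xi_j\psi$. The functions $(1-|z|^2)\,\db\xi_j$ are uniformly bounded and tend to zero pointwise. Hence
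\[
\db\psi_j=-\xi_jh+k\,(1-|z|^2)\,\db\xi_j\longrightarrow-h\qquad\text{in }L^2(V).
\]
Apply Lemma \ref{bochner} to $\psi_i-\psi_j$. By Lemma \ref{hodge}, the sequence $\phi_j=V\ol{\psi_j}$ is Cauchy in $X$. Therefore
\[
\phi:=V\bar\psi\in X,\qquad Q(\phi)\le\|h\|_V^2 .
\]
Since $z\delta_0=0$, equation \eqref{dv} gives $\partial(zv)=v+zg$. Thus
\[
Q(zg,\phi_j)=-\int zv\,\partial\ol{\phi_j}-\int zg\,\ol{\phi_j}=\int v\,\ol{\phi_j}=\int Vv\psi_j .
\]
Letting $j\to\infty$ and using \eqref{key}, we get $Q(zg,\phi)=-\|h\|_V^2$. Consequently
\begin{equation}\label{F1}
F_1:=zg+\phi\qquad\text{satisfies}\qquad Q(F_1)\le Q(zg)-\|h\|_V^2 .
\end{equation}

\subsection*{Step 3: the second competitor}
Put $F_2=mg+\chi$. By \eqref{proj}, $\cD F_2=\bar zv-\bar h$. Expanding the squares and using $|\bar z|=|z|$, we find
\begin{equation}\label{F2}
\begin{aligned}
\|h\|_V^2-\|F_2-\bar zg\|^2&=\|\cD F_2-\bar zv\|_V^2-\|F_2-\bar zg\|^2\\
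&=Q(F_2)+Q(zg)-2\re Q(zF_2,g).
\end{aligned}
\end{equation}
To compute the last term, put $\chi'=c\,mG+\chi\in X$. Then $F_2=\alpha mf+\chi'$, and
\[
zF_2=\alpha f+\alpha(zm-1)f+z\chi'.
\]
Here $(zm-1)f\in C_c^\infty(\D)$ takes the value $-f(0)$ at $0$. By \eqref{null} and Lemma \ref{green}(a)--(c),
\[
Q(f,g)=0,\qquad Q\big((zm-1)f,g\big)=-\bar c\,f(0),\qquad Q(z\chi',g)=0 .
\]
Hence $Q(zF_2,g)=-\alpha\bar c\,f(0)=0$. This is where we use the critical point. Now \eqref{F1} and \eqref{F2} give
\begin{equation}\label{upper}
Q(F_1)+Q(F_2)\le-\|F_2-\bar zg\|^2 .
\end{equation}

\subsection*{Step 4: the contradiction}
We have
\[
(F_1,F_2)=\alpha\,(zf,mf)+(c\,zG+\phi,\ \chi').
\]
The number $\alpha$ is real and the last pair lies in $X\times X$. So $(F_1,F_2)$ is admissible, by Lemma \ref{mult}. Comparing \eqref{upper} with Lemma \ref{hodge}, we conclude that
\begin{equation}\label{eq}
F_2=\bar zg\qquad\text{and}\qquad\cD F_1=\ol{\cD F_2}.
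\end{equation}

Applying $\cD$ to the first equation gives $\bar zv-\bar h=\bar zv-g/V$. So $g=V\bar h$ is smooth in $\D$. By Lemma \ref{green}(d), $c=0$. Hence $\alpha=1$, $g=f$ and $v=u$.

Since $u$ is real, the second equation in \eqref{eq} reads $zu+\cD\phi=zu-h$. Therefore
\[
\db\phi=Vh=\bar f=\db u .
\]
By \eqref{X}, the extension of $\phi$ by zero has $\db$-derivative $\bar f\,\mathbf 1_\D\in L^2(\C)$. By Plancherel's theorem this extension lies in $H^1(\C)$, so $\phi\in H^1_0(\D)$.

The function $u-\phi$ is holomorphic. Its imaginary part $-\im\phi$ is harmonic and lies in $H_0^1(\D)$, so it vanishes. Thus $\phi=u-b$ for a real constant $b$. Using $\int Vu=0$ and \eqref{PD}, we obtain
\[
4\|u\|_V^2\le4\|u-b\|_V^2\le\beta\|\nabla u\|^2=4\beta\|u\|_V^2 .
\]
This is impossible, since $\beta<1$ and $u\neq0$.

Hence $f(0)\ne0$. The point placed at the origin was arbitrary, so Theorem \ref{main} is proved. \qed

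\section{Sharpness: proof of Proposition \ref{sharp}}

Write the metric of the unit sphere as $\sech^2t\,(dt^2+d\theta^2)$. For $T>0$, let $S_T$ be the cap $\{t<T\}$, including its pole, and put $\mu_T=\mu(S_T)$. A separated eigenfunction $y(t)e^{i\ell\theta}$ with eigenvalue $\lambda$ satisfies
\[
-y''+\ell^2y=\lambda\,y\sech^2t,\qquad y'(T)=0.
\]
The lowest eigenvalue increases strictly with $|\ell|$. If $Y$ is a nonconstant eigenfunction with $\ell=0$, then $Y'\cosh t$ solves the equation with $\ell=1$ and the same $\lambda$, and it vanishes at $T$. So this $\lambda$ is strictly larger than the lowest Neumann eigenvalue for $\ell=1$. It follows that every second Neumann eigenfunction has the form $y(t)\cos(\theta-\theta_0)$, where $y>0$ and
\[
y''=(1-\mu_T\sech^2t)\,y,\qquad y'(T)=0 .
\]

We have $\mu_T<2$. Otherwise Proposition \ref{gap}, after scaling, would give $\mu_T|S_T|\le4\pi$, whereas $|S_T|>2\pi$. So if $\cosh^2T>2$, then $y''(T)>0$. Since $y'(T)=0$, we get $y(t)>y(T)$ for $t$ slightly less than $T$. The maximum and minimum of the eigenfunction are thus attained only in the interior.

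It remains to show that $\mu_T\to2$ as $T\to\infty$. Let $\xi$ equal $1$ for $t\le T/2$ and $0$ for $t\ge T$, and be linear in between. Put $E=\int_{-\infty}^T(y'^2+y^2)\,dt$. The first positive eigenvalue of the whole sphere is $2$. Testing it with $\xi y\cos\theta$ gives
\[
2\int\xi^2y^2\sech^2t\,dt\le\int\big(((\xi y)')^2+(\xi y)^2\big)\,dt\le(1+2/T)^2E.
\]
Therefore
\[
\frac2{\mu_T}=\frac2E\int_{-\infty}^Ty^2\sech^2t\,dt\le(1+2/T)^2+2\sech^2(T/2)\longrightarrow1 .
\]
For $c>1/2$ and large $T$, we thus have $K=1\le c\mu_T$. \qed

\section{Mixed boundary conditions}\label{sec:mixed}

Let $S$ have finite area and be conformally $\D$. Let $\Gamma$ and $\Gamma'$ be the two open arcs into which two distinct points divide $\partial\D$. Write $H^1_\Gamma$ for the space of functions in $H^1(\D)$ with zero trace on $\Gamma$. Let $\lambda(\Gamma)$ be the infimum of the Rayleigh quotient of $S$ over $\cH_\Gamma=H^1(S)\cap H^1_\Gamma$. A minimizer is a first eigenfunction with Dirichlet conditions on $\Gamma$ and Neumann conditions on $\Gamma'$.

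\begin{theorem}\label{mixed}
Suppose that $\lambda(\Gamma)<\lambda(\Gamma')$ and $K\le\lambda(\Gamma)/2$. Then a real minimizer $u$ for $\lambda(\Gamma)$ has no critical point in $S$.
\end{theorem}

On a bounded simply connected planar Lipschitz domain, the hypotheses hold for all sufficiently short arcs $\Gamma$. Indeed, as $\Gamma$ shrinks, $\lambda(\Gamma)\to0$ while $\lambda(\Gamma')$ stays bounded below. For short arcs on convex domains the conclusion is due to Hatcher \cite{Hat}.

\begin{proof}
Scale so that $\lambda(\Gamma)=2$, and put $\beta=\lambda(\Gamma)/\lambda(\Gamma')<1$. Use the notation of Section \ref{sec:form}. Now \eqref{PN} and \eqref{weak} hold for all $w\in\cH_\Gamma$, and \eqref{PD} holds for all $w\in\cH_{\Gamma'}$. By truncation, these two spaces are dense in $H^1_\Gamma$ and $H^1_{\Gamma'}$ respectively. We need two standard facts. The first is
\begin{equation}\label{jac}
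\int dp\wedge dq=0\qquad(p\in H^1_\Gamma,\ q\in H^1_{\Gamma'}).
\end{equation}
To see this, use truncation and logarithmic cutoffs to assume that $p$ vanishes near the two endpoints. A partition of unity then reduces \eqref{jac} to the case where one factor lies in $H_0^1(\D)$.

Second, suppose that an $L^2$ form $\omega$ satisfies $\int\omega\wedge dq=0$ for all $q\in H^1_{\Gamma'}$. Then $\omega=dp$ with $p\in H^1(\D)$, and the trace of $p$ has zero derivative on $\Gamma$. As $\Gamma$ is connected, we may take $p\in H^1_\Gamma$. Together, the two facts show that \eqref{helm} holds with $p\in H^1_\Gamma$ and $q\in H^1_{\Gamma'}$.

Keep the space $X$ unchanged. Call a pair admissible if \eqref{adm} holds for $w\in\cH_\Gamma$ and \eqref{adm2} holds for $w\in\cH_{\Gamma'}$. Pairs in $X\times X$ are admissible, and the proof of Lemma \ref{hodge} applies with no subtraction of means.

The proof of Lemma \ref{mult} gives \eqref{adm} for $(zf,mf)$ and $w\in\cH_\Gamma$. For this pair, \eqref{adm2} is equivalent to
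\[
\int\big(f\,\db(zw)-\bar f\,\partial(\bar mw)\big)=\int Vu\,(z-\bar m)w\qquad(w\in\cH_{\Gamma'}).
\]
This follows from \eqref{w0} and from \eqref{jac} with $p=u$ and $q=zw$.

Identity \eqref{null} and Lemmas \ref{bochner} and \ref{green} are unchanged. So is Section \ref{sec:proof}, up to the conclusion that $f(0)=0$ implies $u-b\in H^1_0(\D)$ for a constant $b$. Since $u$ vanishes on $\Gamma$, we have $b=0$. Then $u\in\cH_{\Gamma'}$, so $\lambda(\Gamma')\le\lambda(\Gamma)$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bandle} C. Bandle, \emph{Isoperimetric Inequalities and Applications}, Pitman, 1980.

\bibitem{Ban1} R. Ba\~nuelos, \emph{Hot spots: from smooth to nonsmooth simply connected planar domains}, arXiv:2610.32920.

\bibitem{Ban2} R. Ba\~nuelos, \emph{Hot spots on simply connected Lipschitz domains}, arXiv:2611.41035.

\bibitem{Bol} G. Bol, \emph{Isoperimetrische Ungleichungen f\"ur Bereiche auf Fl\"achen}, Jahresber. Deutsch. Math.-Verein. 51 (1941), 219--257.

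\bibitem{Bur} K. Burdzy, \emph{Removing boundary smoothness from the hot-spots conclusion in the simple-eigenvalue case}, arXiv:2610.12622.

\bibitem{BW} K. Burdzy and W. Werner, \emph{A counterexample to the ``hot spots'' conjecture}, Ann. of Math. 149 (1999), 309--317.

\bibitem{CGY} H. Chen, C. Gui and R. Yao, \emph{Uniqueness of critical points of the second Neumann eigenfunctions on triangles}, Invent. Math. (2026).

\bibitem{DJYZ} H. Deng, X. Jiang, X. Yang and J. Zou, \emph{Strict hot spots of second Neumann eigenfunctions on simply connected Lipschitz domains in two-dimensional space forms}, arXiv:2611.38451.

\bibitem{Fr} P. Freitas, \emph{Closed nodal lines and interior hot spots of the second eigenfunction of the Laplacian on surfaces}, Indiana Univ. Math. J. 51 (2002), 305--316.

\bibitem{Hat} L. Hatcher, \emph{A hot spots theorem for the mixed eigenvalue problem with small Dirichlet region}, J. Spectr. Theory 15 (2025), 1367--1382.

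\bibitem{HJS} H. Hedenmalm, S. Jakobsson and S. Shimorin, \emph{A biharmonic maximum principle for hyperbolic surfaces}, J. Reine Angew. Math. 550 (2002), 25--75.

\bibitem{Her} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A 270 (1970), 1645--1648.

\bibitem{JM} C. Judge and S. Mondal, \emph{Euclidean triangles have no hot spots}, Ann. of Math. 191 (2020), 167--211; \emph{Erratum}, ibid. 195 (2022), 337--362; arXiv:1802.01800.

\bibitem{KT} D. Krej\v{c}i\v{r}\'{\i}k and M. Tu\v{s}ek, \emph{Location of hot spots in thin curved strips}, J. Differential Equations 266 (2019).

\bibitem{Li} Y. Li, \emph{Strict hot spots and absence of interior critical points on simply connected planar H\"older domains}, arXiv:2611.29324.

\bibitem{OAI} OpenAI, \emph{Strict hot spots and absence of interior critical points on smooth simply connected planar domains}, preprint, 24 September 2026. See also the exposition by R. Ba\~nuelos, arXiv:2611.41068.

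\bibitem{Pin} Pineda Montoya, Gallego Gonz\'alez, Porras Barrera and R\'ua Mu\~noz, \emph{First Neumann eigenfunctions on piecewise smooth Jordan domains with convex corners}, arXiv:2611.26403.

\bibitem{PS} L. Provenzano and A. Savo, \emph{On the isoperimetric inequality for the first positive Neumann eigenvalue on the sphere}, arXiv:2603.04236.

\bibitem{Roh} J. Rohleder, \emph{A new approach to the hot spots conjecture}, arXiv:2106.05224.

\end{thebibliography}

\end{document}
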